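\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\bg}{\mathbf{g}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Nonspherical static stars]{Nonspherical static fluid stars with a positive cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By results of Lindblom, Beig--Simon and Masood-ul-Alam, a static, asymptotically flat perfect fluid star is spherically symmetric under suitable assumptions on the equation of state. We show that this rigidity is lost when the cosmological constant $\Lambda$ is positive, however small it is. We construct static solutions of the Einstein--Euler equations that consist of a single nonspherical fluid body with positive density and pressure, surrounded by vacuum up to a smooth cosmological horizon. They exist for every equation of state with positive surface density and all small $\Lambda$ outside a discrete set. For stiff polytropes and every small $\Lambda$ we obtain stars with no continuous spatial symmetry. The proof combines a bifurcation analysis of a Newtonian free boundary problem with a fixed point argument near the round four-sphere.
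\end{abstract}

\maketitle

\section{Introduction}

A static spacetime metric $-V^2dt^2+g$ on $\R\times M$, $\dim M=3$, solves the Einstein equations for a perfect fluid with energy density $\rho$ and pressure $p$ if
\begin{equation}\label{static}
\begin{cases}
V\Ric_g-\nabla^2V=\big(\Lambda+4\pi(\rho-p)\big)Vg,\\
\Delta_g V=\big(4\pi(\rho+3p)-\Lambda\big)V.
\end{cases}
\end{equation}
Here $\Lambda$ is the cosmological constant. Inside the fluid, $\rho$ is a given function of $p$, the equation of state. Outside, $\rho=p=0$. The surface of the fluid is a free boundary, on which the pressure has to vanish.

In Newtonian gravity an isolated fluid at rest is a ball, see \cite{Li}. The relativistic counterpart, which goes back to Avez and K\"unzle \cite{Av,Ku}, is usually stated as follows.

\medskip
{\bf Fluid ball conjecture:} A static, asymptotically flat perfect fluid star is spherically symmetric.
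\medskip

Lindblom proved it for fluids of constant density \cite{Lin}, using the positive mass theorem in a way introduced by Masood-ul-Alam \cite{M87}. Wider classes of equations of state were treated in \cite{BS,LM}, and a proof for piecewise $C^1$ nondecreasing equations of state is given in \cite{M07}.

All these results concern $\Lambda=0$. If $\Lambda>0$, the asymptotically flat end is replaced by a cosmological horizon, on which $V$ vanishes. Spherical fluid solutions have been studied in this setting, see for instance \cite{BF}. For black holes, spherical symmetry can fail: Dias, Gibbons, Santos and Way found static binaries numerically \cite{DGSW}, and their work has motivated the recent construction of axisymmetric static solutions by LeFloch and Rozoy \cite{LR}. In a binary, the cosmological repulsion holds two separate objects apart.

The question we address is whether a \emph{single} fluid body at rest must be round when $\Lambda>0$. We are not aware of any previous symmetry theorem or rigorous counterexample in this case. We shall see that the answer is negative, even for the simplest topology and with no black holes present.

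Throughout, an \emph{equation of state} is a continuous nondecreasing function $\rho(p)$, $p\geq0$, which is positive for $p>0$ and satisfies $\int_0^1dp/\rho(p)<\infty$. We speak of a \emph{liquid} if $\rho_0:=\rho(0)>0$. Constant density and the affine laws $p=c_s^2(\rho-\rho_0)$ are examples.

\begin{definition}\label{star}
A static star is a solution of \eqref{static} with the following properties.
\begin{enumerate}
\item $M$ is a closed $3$-ball, $V>0$ in its interior, and $V=0$, $dV\neq0$ on $\partial M$.
\item The fluid fills an open set $\mathcal B$, whose closure is a closed ball of class $C^1$ in the interior of $M$.
\item The pressure is continuous, $p>0$ and $\rho=\rho(p)$ in $\mathcal B$, and $\rho=p=0$ outside $\mathcal B$.
\item $g$ and $V$ belong to $W^{2,s}$ for all $s<\infty$, and are smooth on $M\setminus\overline{\mathcal B}$.
\end{enumerate}
Its degree of symmetry is the dimension of the space of Killing fields $X$ of $(M\setminus\overline{\mathcal B},g)$ with $X(V)=0$.
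\end{definition}

A spherically symmetric star has degree of symmetry at least $3$. Our results are the following.

\begin{theorem}\label{liquid}
There exist $\sigma>0$ and a set $\mathcal E\subset(0,2/5)$, which can accumulate only at $0$, such that the following holds for every liquid. Let $\lambda=\Lambda/(4\pi\rho_0)$.
\begin{enumerate}
\item[a)] If $\lambda\in(0,2/5)\setminus\mathcal E$, then for every sufficiently small central pressure there is an axisymmetric static star with degree of symmetry $1$.
\item[b)] If $0<|\lambda-2/3|<\sigma$, then for every sufficiently small central pressure there is a static star with degree of symmetry $0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{gas}
There exists $\gamma_0>1$ with the following property. For every polytrope $p=\kappa\rho^\gamma$ with $\kappa>0$, $\gamma\geq\gamma_0$, and every sufficiently small $\Lambda>0$, there is a static star with degree of symmetry $0$.
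\end{theorem}

The stars in Theorem \ref{liquid}, a) are close to spheroids, which can be taken prolate or oblate. The other stars have the symmetries of a cube.

The proof starts from bodies which are small compared with the horizon. Their limit shape $\Omega\subset\R^3$ solves a free boundary problem: the Newtonian potential of $\Omega$ plus $\lambda|y|^2/6$ is constant on $\partial\Omega$. Balls solve this problem for all $\lambda\in(0,1)$, and they degenerate at $\lambda=2(\ell-1)/(2\ell+1)$, $\ell\geq2$. We prove that the bifurcations with $\ell=2$ and $\ell=4$ are transcritical, and in this way we obtain \emph{nondegenerate} nonspherical solutions. Ellipsoidal Newtonian equilibria with a cosmological term have been considered before, see \cite{BMN}. The use of a polyhedral group to reduce the kernel is also a known device, see \cite{Bu} and, for overdetermined problems, \cite{Ru}.

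We then turn each nondegenerate solution into an exact solution of \eqref{static}. Relativistic bodies were obtained from Newtonian ones by Heilig for rotating fluids \cite{He} and by Andersson, Beig and Schmidt for elastic matter \cite{ABS}. As in those works, we solve a gauge-reduced system and recover the gauge condition from the Bianchi identity. The horizon is handled by passing to the Riemannian metric $V^2d\tau^2+g$, as in \cite{ACD}. In our case this metric lives on $\Sp^4$.

The delicate point is the surface of the star. The density jumps there, or has unbounded slope, so the matter terms are not differentiable functions of the unknowns in the natural spaces. For this reason we apply the inverse function theorem only to the Newtonian shape operator. The relativistic and compressible corrections are treated by the Schauder fixed point theorem, which only requires them to be continuous and small.

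Let us point out a consequence of Theorem \ref{liquid}: for each $\Lambda>0$ there are nonspherical static stars of constant density, with arbitrarily large density. Hence Lindblom's theorem does not extend to any positive $\Lambda$. Our results say nothing about the asymptotically flat problem. Indeed, as $\Lambda/\rho_0\to0$ the spheroids degenerate into needles or discs.

Section 2 fixes the notation and states Theorem \ref{main}, which passes from Newtonian to relativistic solutions. The Newtonian solutions are constructed in Section 3. The reduced Einstein equations are solved in Section 4, and their limit for small bodies is computed in Section 5. Section 6 completes the proofs. The Appendix contains a computation for the two symmetry groups that we use.

\section{Notations and preliminaries}

We fix $\alpha=1/4$. By $G$ we denote a closed subgroup of $O(3)$ which contains the three reflections $y_i\mapsto-y_i$. The subscript $G$ indicates $G$-invariant functions. For a bounded, compactly supported function $f$ on $\R^3$ we write
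\[
N[f](y)=\int_{\R^3}\frac{f(y')}{4\pi|y-y'|}\,dy',\qquad -\Delta N[f]=f.
\]
Given $\lambda\in(0,1)$ and a positive function $r\in C^{1,\alpha}_G(\Sp^2)$, let
\[
\Omega_r=\{t\omega:\ \omega\in\Sp^2,\ 0\leq t<r(\omega)\},\qquad N_r=N[\chi_{\Omega_r}],
\]
and define
\begin{equation}\label{defF}
\varphi_{\lambda,r}(y)=1+N_r(y)-N_r(0)+\frac{\lambda}{6}|y|^2,\qquad
F(\lambda,r)(\omega)=\varphi_{\lambda,r}\big(r(\omega)\omega\big).
\end{equation}
If $r_j\to r$ uniformly, then $\varphi_{\lambda,r_j}\to\varphi_{\lambda,r}$ in $C^1_{loc}(\R^3)$. We denote the radial derivative by $\partial_{\rm rad}$.

\begin{definition}
The pair $(\lambda,r)$ is a figure if $F(\lambda,r)=0$, $\varphi_{\lambda,r}>0$ in $\Omega_r$, and $\partial_{\rm rad}\varphi_{\lambda,r}<0$ on $\partial\Omega_r$. It is nondegenerate if $D_rF(\lambda,r)$ is an isomorphism of $C^{1,\alpha}_G(\Sp^2)$. We denote by $d(r)$ the dimension of the space of Euclidean Killing fields tangent to $\partial\Omega_r$.
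\end{definition}

The differentiability of $F$ is proved in Lemma \ref{analytic}, by means of the following result.

\begin{thmx}[\cite{LdCR}]\label{layer}
For an embedding $\Theta\in C^{1,\alpha}(\Sp^2,\R^3)$ with area element $J_\Theta$, and $f\in C^{0,\alpha}(\Sp^2)$, let
\[
\mathcal S(\Theta,f)(\omega)=\int_{\Sp^2}\frac{f(\omega')J_\Theta(\omega')}{4\pi|\Theta(\omega)-\Theta(\omega')|}\,d\omega'.
\]
Then $\mathcal S$ is a real analytic map with values in $C^{1,\alpha}(\Sp^2)$.
\end{thmx}

It is convenient to describe the equation of state through the enthalpy
\[
H(p)=\int_0^p\frac{ds}{\rho(s)+s}.
\]
Let $P:[0,H_\infty)\to[0,\infty)$ be its inverse, and $\varrho=\rho\circ P$. Then $\varrho$ is continuous and nondecreasing, $P$ is of class $C^1$, and
\begin{equation}\label{P}
P'=\varrho+P,\qquad P(0)=0.
\end{equation}

The next theorem says that a nondegenerate figure survives for any fluid which is weakly relativistic and almost homogeneous.

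\begin{theorem}\label{main}
Let $(\lambda,r_0)$ be a nondegenerate figure. There exists $\delta\in(0,1)$ with the following property. Let $\Lambda>0$ and $\rho_*=\Lambda/(4\pi\lambda)$. Suppose that an equation of state and a number $h\in(0,\delta)$ satisfy $h/\delta<H_\infty$ and
\begin{equation}\label{homog}
\Big|\frac{\varrho(sh)}{\rho_*}-1\Big|<\delta\qquad\mbox{for all } s\in[\delta,1/\delta].
\end{equation}
Then there is a $G$-invariant static star with central pressure $P(h)$ and degree of symmetry at most $d(r_0)$.
\end{theorem}

In the coordinates of Section 4, the body is a dilation of a set $\Omega_r$, and $r\to r_0$ in $C^{1,\alpha}$ as $\delta\to0$.

\section{The family of Newtonian figures}

In this section we construct nondegenerate figures with $d(r)=1$ and with $d(r)=0$.

\begin{lemma}\label{analytic}
The map $F$ is real analytic, with values in $C^{1,\alpha}_G(\Sp^2)$, and
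\begin{equation}\label{DF}
D_rF(\lambda,r)w=mw+Kw,
\end{equation}
where $m(\omega)=\partial_{\rm rad}\varphi_{\lambda,r}(r(\omega)\omega)$ and
\[
Kw(\omega)=\int_{\Sp^2}\frac{w(\omega')r(\omega')^2}{4\pi|r(\omega)\omega-r(\omega')\omega'|}\,d\omega'-\frac1{4\pi}\int_{\Sp^2}wr.
\]
At a figure, $D_rF$ is the sum of an isomorphism and a compact operator.
\end{lemma}

\begin{proof}
Let $\Theta(\omega)=r(\omega)\omega$ and let $\nu(\omega)$ be the outer unit normal at $\Theta(\omega)$. The map $r\mapsto\nu\in C^{0,\alpha}$ is analytic. Since $\dv(y/|y|)=2/|y|$, the divergence theorem gives
\[
N_r\circ\Theta=\tfrac12\,\mathcal S(\Theta,\Theta\cdot\nu)-\tfrac12\,\Theta\cdot\mathcal S(\Theta,\nu).
\]
Moreover $N_r(0)=\frac1{8\pi}\int_{\Sp^2}r^2$. Hence $F$ is analytic by Theorem \ref{layer}.

It suffices to check \eqref{DF} pointwise. With $y_t=(r+tw)(\omega)\,\omega$ we have
\[
N_{r+tw}(y_t)=N_r(y_t)+\int_{\Sp^2}\int_{r(\omega')}^{(r+tw)(\omega')}\frac{s^2\,ds\,d\omega'}{4\pi|y_t-s\omega'|}.
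\]
The function $N_r$ is of class $C^1$, and the integrand is bounded by $C/|\omega-\omega'|$. So \eqref{DF} follows by dominated convergence.

By Theorem \ref{layer}, $K$ maps $C^{0,\alpha}$ continuously into $C^{1,\alpha}$, and therefore it is compact on $C^{1,\alpha}$. Taking $w=1$ in \eqref{DF} we see that $m\in C^{1,\alpha}$. Finally, $m<0$ at a figure.
\end{proof}

Let $R_\lambda=\sqrt{6/(1-\lambda)}$. The constant function $r=R_\lambda$ gives a figure, for which $\varphi_{\lambda,r}=1-(1-\lambda)|y|^2/6$ inside the ball. We set
\[
\mathcal F(\lambda,w)=R_\lambda^{-2}F\big(\lambda,R_\lambda(1+w)\big),
\]
and denote by $\Pi_n$ the projection onto the spherical harmonics of degree $n$.

\begin{lemma}\label{expansion}
If $w$ is a finite sum of spherical harmonics, then
\[
\mathcal F(\lambda,tw)=t\mathcal F_1+t^2\mathcal F_2+O(t^3),
\]
where
\begin{align*}
\mathcal F_1&=\sum_{n\geq1}\frac{\Pi_nw}{2n+1}-\frac{1-\lambda}{3}\,w,\\
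\mathcal F_2&=\sum_{n\geq1}\frac{1}{2n+1}\Big(n\,w\,\Pi_nw+\frac{1-n}{2}\,\Pi_n(w^2)\Big)-\frac{1-\lambda}{6}\,w^2 .
\end{align*}
\end{lemma}

\begin{proof}
The function $u_t=N_{1+tw}-N_{1+tw}(0)+|y|^2/6$ is harmonic in $\Omega_{1+tw}$. By scaling,
\begin{equation}\label{Fu}
\mathcal F(\lambda,tw)(\omega)=u_t\big((1+tw)\omega\big)-\frac{1-\lambda}{6}\,(2tw+t^2w^2).
\end{equation}
For $|y|\leq1/2$, the Legendre expansion of the Newtonian kernel gives
\[
u_t(y)=\sum_{n\geq1}\frac{|y|^n}{2n+1}\,\Pi_n\Big(\int_1^{1+tw}s^{1-n}\,ds\Big)\Big(\frac y{|y|}\Big).
\]
Thus $u_t=\tilde u_t+O(t^3)$ for $|y|\leq1/2$, where $\tilde u_t$ is the harmonic polynomial
\[
\tilde u_t(y)=\sum_{n\geq1}\frac{|y|^n}{2n+1}\,\Pi_n\Big(tw+\frac{1-n}2\,t^2w^2\Big)\Big(\frac y{|y|}\Big).
\]

We claim that the same estimate holds on $\partial\Omega_{1+tw}$. By Lemma \ref{analytic} and \eqref{Fu}, the function $(u_t-\tilde u_t)((1+tw)\omega)$ is a convergent power series $\sum_jt^jb_j(\omega)$. Suppose that its first nonzero coefficient is $b_j$, with $j\leq2$. By the maximum principle, $t^{-j}(u_t-\tilde u_t)$ converges locally uniformly in the unit ball to the harmonic extension of $b_j$. This extension vanishes for $|y|\leq 1/2$, so $b_j=0$, a contradiction.

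We can therefore replace $u_t$ by $\tilde u_t$ in \eqref{Fu}, up to $O(t^3)$. Expanding $(1+tw)^n$ we conclude.
\end{proof}

In particular, $D_w\mathcal F(\lambda,0)$ acts on the harmonics of degree $n\geq1$ as multiplication by
\[
\frac{\lambda-\lambda_n}{3},\qquad\mbox{where }\lambda_n=\frac{2(n-1)}{2n+1},
\]
and on the constants as multiplication by $(\lambda-1)/3$. Given $\ell\geq2$, we consider the following condition on the group:
\begin{enumerate}
\item[$(G_\ell)$] The $G$-invariant spherical harmonics of degree $\ell$ are the multiples of one function $Y$, and $\int_{\Sp^2}Y^3\neq0$.
\end{enumerate}
In the Appendix we check that $G=O(2)\times\mathbb Z_2$ satisfies $(G_2)$, and that the full symmetry group of the cube satisfies $(G_4)$.

\begin{proposition}\label{bif}
Assume $(G_\ell)$. Near $(\lambda_\ell,0)$, the zeros of $\mathcal F$ with $w\neq0$ form a curve
\[
\big(\lambda(s),\,sY+O(s^2)\big),\qquad s\neq0,
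\]
where $\lambda(s)$ is analytic, $\lambda(0)=\lambda_\ell$ and $\lambda'(0)\neq0$. For small $s\neq0$ they correspond to nondegenerate figures.
\end{proposition}

\begin{proof}
The operator $D_w\mathcal F(\lambda_\ell,0)$ is Fredholm of index zero, with kernel $\R Y$ and range $Y^\perp$. We perform a Lyapunov--Schmidt reduction, in the spirit of \cite{CR}. The projection of the equation $\mathcal F=0$ onto $Y^\perp$ is uniquely solved by $w=sY+z(\lambda,s)$, where $z\perp Y$ is analytic. We have $z=O(s^2)$, because $\mathcal F(\lambda,0)=0$ and $Y$ is an eigenfunction of $D_w\mathcal F(\lambda,0)$ for all $\lambda$.

The $Y$-component of $\mathcal F(\lambda,sY+z)$ has the form $s f(\lambda,s)Y$, with $f$ analytic. Since $(1-\lambda_\ell)/3=1/(2\ell+1)$, Lemma \ref{expansion} gives $f(\lambda,0)=(\lambda-\lambda_\ell)/3$ and
\[
\beta:=\partial_sf(\lambda_\ell,0)=\frac{\ell+\frac{1-\ell}2-\frac12}{2\ell+1}\,\frac{\int Y^3}{\int Y^2}
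=\frac{\ell}{2(2\ell+1)}\,\frac{\int Y^3}{\int Y^2}\neq0 .
\]
So the equation $f=0$ defines a curve $\lambda(s)$ with $\lambda'(0)=-3\beta$.

The $Y^\perp$-block of $D_w\mathcal F$ is invertible near $(\lambda_\ell,0)$, and its Schur complement is $\partial_s(sf)$. On the curve this equals $s(\beta+o(1))$, which proves the nondegeneracy.

Finally, $\varphi_{\lambda,r}$ vanishes on $\partial\Omega_r$ and is $C^1$-close to the function associated with the ball. This implies the sign conditions in the definition of a figure.
\end{proof}

\begin{proposition}\label{figures}
There exist $\sigma>0$ and a set $\mathcal E\subset(0,2/5)$, which can accumulate only at $0$, such that:
\begin{enumerate}
\item[a)] For $G=O(2)\times\mathbb Z_2$ and $\lambda\in(0,2/5)\setminus\mathcal E$, there is a nondegenerate figure with $d(r)=1$. It can be chosen to be a prolate or an oblate spheroid.
\item[b)] For $G$ the group of the cube and $0<|\lambda-2/3|<\sigma$, there is a nondegenerate figure with $d(r)=0$.
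\end{enumerate}
\end{proposition}

\begin{proof}
We begin with b). Since $\lambda_4=2/3$ and $\lambda'(0)\neq0$, Proposition \ref{bif} gives a nondegenerate figure, different from a ball, for each $\lambda\neq2/3$ close to $2/3$. A Killing field tangent to $\partial\Omega_r$ vanishes at the barycenter, which is the origin. These fields therefore form a $G$-invariant subspace of $\mathfrak{so}(3)$. The group of the cube acts irreducibly on $\mathfrak{so}(3)$, and $\Omega_r$ is not a ball. Hence $d(r)=0$.

\medskip
For a), consider a spheroid with semiaxes $(c,c,ct)$, $t>0$. In its interior the potential is $N(0)-\frac12\big(A_1(y_1^2+y_2^2)+A_3y_3^2\big)$, where
\[
A_1=\frac t2\int_0^\infty\frac{du}{(1+u)^2(t^2+u)^{1/2}},\qquad
A_3=\frac t2\int_0^\infty\frac{du}{(1+u)(t^2+u)^{3/2}},
\]
and $2A_1+A_3=1$, see \cite[Chapter 3]{Ch}. Define
\[
\hat\lambda(t)=\frac{3t}2\int_0^\infty\frac{u\,du}{(1+u)^2(t^2+u)^{3/2}},\qquad
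I(t)=\frac t2\int_0^\infty\frac{du}{(1+u)^2(t^2+u)^{3/2}} .
\]
Then $A_1-\hat\lambda/3=t^2I$ and $A_3-\hat\lambda/3=I$. In particular,
\[
0<\hat\lambda<3\min\{A_1,A_3\}\leq1.
\]
For $\lambda=\hat\lambda(t)$, the function in \eqref{defF} is given inside the spheroid by
\[
1-\frac{t^2I}{2}\Big(y_1^2+y_2^2+\frac{y_3^2}{t^2}\Big).
\]
The choice $c^2=2/(t^2I)$ then yields a figure $(\hat\lambda(t),r_t)$, which depends analytically on $t\in(0,\infty)$. It satisfies $d(r_t)=1$ for $t\neq1$. Moreover,
\[
\hat\lambda(1)=\frac32\int_0^\infty\frac{u\,du}{(1+u)^{7/2}}=\frac25=\lambda_2 .
\]

For $t\neq1$ close to $1$ these figures lie on the curve of Proposition \ref{bif}, so they are nondegenerate. By Lemma \ref{analytic} and the analytic Fredholm theorem, the set $T$ of those $t$ for which the figure is degenerate has no accumulation point in $(0,\infty)$.

Now $A_1\to0$ as $t\to0$, and $A_3\to0$ as $t\to\infty$. Hence $\hat\lambda(t)\to0$ at both ends. It follows that $\mathcal E=\hat\lambda(T)\cap(0,2/5)$ can accumulate only at $0$. It also follows that each value in $(0,2/5)$ is attained by $\hat\lambda$ both in $(0,1)$ and in $(1,\infty)$.
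\end{proof}

\section{The reduced Einstein equations}

From now on $\lambda\in(0,1)$ is fixed and $a=3/\lambda$. We write $\rho=\rho_*\mu$ and $p=\rho_*q$, where $\rho_*=\Lambda/(4\pi\lambda)$, and we multiply $g$ by $\Lambda/3$. By the formulas for the Ricci tensor of a warped product, \eqref{static} is then equivalent to the following equation for the Riemannian metric $\bg=V^2d\tau^2+g$:
\begin{equation}\label{E4}
\Ric_\bg-3\bg=S(\bg,\mu,q):=a\big[(\mu-q)\,\bg-2(\mu+q)\,\theta\otimes\theta\big].
\end{equation}
Here $\theta=V\,d\tau$ is the unit $1$-form in the direction of $\partial_\tau$.

Let $\Sp^4=\{(x,z)\in\R^3\times\R^2:\ |x|^2+|z|^2=1\}$ and let $\tau$ be the angular coordinate of $z$. In the region $|x|<1$ the round metric is
\[
\bg_0=(1-|x|^2)\,d\tau^2+|dx|^2+\frac{(x\cdot dx)^2}{1-|x|^2}.
\]
It solves \eqref{E4} with $\mu=q=0$, and corresponds to de Sitter space.

We call a tensor on $\Sp^4$ \emph{invariant} if it is preserved by $G\times O(2)$. This group contains the reflection $\tau\mapsto-\tau$. Hence every invariant metric has the form $V^2d\tau^2+g$, where $g$ is its restriction to the closed $3$-ball
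\[
M=\{(x,z)\in\Sp^4:\ z_2=0,\ z_1\geq0\},
\]
and $V=|\partial_\tau|_\bg=z_1|\partial_{z_2}|_\bg$ on $M$. In particular, condition (1) of Definition \ref{star} holds automatically.

Following DeTurck \cite{DT}, let $W^c=\bg^{ab}\big(\Gamma(\bg)-\Gamma(\bg_0)\big)^c_{ab}$, and consider the reduced equation
\begin{equation}\label{red}
\Ric_\bg-3\bg-\tfrac12\mathcal L_W\bg=S(\bg,\mu,q).
\end{equation}
Its principal part is $-\frac12\bg^{ab}\partial_a\partial_b\bg$. The linearization of its left-hand side at $\bg_0$ is
\begin{equation}\label{L}
Lk=\tfrac12\big(\nabla^*\nabla k+2k-2(\tr k)\,\bg_0\big).
\end{equation}

\begin{proposition}\label{reduced}
Let $\mu,q\in L^6(\Sp^4)$ be invariant and supported in $\{|x|\leq1/2\}$, and suppose that $\zeta=\|\mu\|_{L^6}+\|q\|_{L^6}$ is small. Then \eqref{red} has a unique invariant solution $\bg=\bg_0+k$ with $k$ small in $W^{2,6}$. It depends continuously on $(\mu,q)$, and
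\begin{equation}\label{est}
\|k\|_{W^{2,6}}\leq C\zeta,\qquad \|Lk-S(\bg_0,\mu,q)\|_{L^6}\leq C\zeta^2 .
\end{equation}
The solution is smooth outside the support of $(\mu,q)$. If $\mu$ and $q$ are bounded, it belongs to $W^{2,s}$ for all $s<\infty$.
\end{proposition}

\begin{proof}
The operator $2L$ acts on trace-free tensors as $\nabla^*\nabla+2$, and on multiples of $\bg_0$ as $-\Delta-6$. The eigenvalues of $-\Delta$ on $\Sp^4$ are $n(n+3)=0,4,10,\dots$ So the self-adjoint elliptic operator $L$ has trivial kernel, and it is an isomorphism from $W^{2,6}$ onto $L^6$. It commutes with $G\times O(2)$.

Since $W^{2,6}(\Sp^4)\subset C^{1,1/3}$, both sides of \eqref{red} are smooth functions of $(k,\mu,q)\in W^{2,6}\times L^6\times L^6$ near the origin, with values in $L^6$. Here we use that $\partial_\tau$ does not vanish on $\{|x|\leq1/2\}$. Moreover $S$ is linear in $(\mu,q)$. The Implicit Function Theorem and Taylor's formula give the solution and \eqref{est}. The last assertions follow from $L^s$ and Schauder estimates.
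\end{proof}

Next we show that the gauge term vanishes when the fluid is in equilibrium.

\begin{lemma}\label{gauge}
In Proposition \ref{reduced}, suppose that $\mu$ is bounded, $q$ is Lipschitz, and
\begin{equation}\label{euler}
dq+(\mu+q)\,d\log V=0\qquad\mbox{almost everywhere.}
\end{equation}
If $\zeta$ is smaller than a constant depending only on $a$ and $G$, then $W=0$. Thus $\bg$ solves \eqref{E4}.
\end{lemma}

\begin{proof}
For a symmetric tensor $A$ and a smooth vector field $Z$, let
\[
\mathcal D(A,Z)=\int_{\Sp^4}\big\langle A-\tfrac12(\tr A)\bg,\nabla Z\big\rangle,
\]
where all operations refer to $\bg$. Clearly $\mathcal D(\bg,Z)=0$. Also $\mathcal D(\Ric_\bg,Z)=0$: this is the contracted Bianchi identity, which extends to $W^{2,6}$ metrics by approximation.

We have $S-\frac12(\tr S)\bg=2a\big[q\bg-(\mu+q)\theta\otimes\theta\big]$. The unit field $E=V^{-1}\partial_\tau$ satisfies $\nabla_EE=-\nabla\log V$, so that
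\[
\langle\nabla_EZ,E\rangle=E\langle Z,E\rangle+Z(\log V).
\]
The first term has zero integral along each $\tau$-circle. Therefore, by \eqref{euler},
\[
\mathcal D(S,Z)=-2a\int_{\Sp^4}\big(Z(q)+(\mu+q)Z(\log V)\big)=0 .
\]
From \eqref{red} and by density we deduce that
\begin{equation}\label{form}
\mathcal Q_\bg(W,Z):=\int_{\Sp^4}\big\langle\mathcal L_W\bg-(\dv W)\bg,\nabla Z\big\rangle=0\qquad\mbox{for all }Z\in H^1.
\end{equation}

The bilinear form $\mathcal Q_\bg$ on $H^1\times H^1$ depends continuously on $\bg\in C^1$. The form $\mathcal Q_{\bg_0}$ is associated with the elliptic operator $\nabla^*\nabla-3$, that is, with the Hodge Laplacian minus $6$. Let $X$ be in its kernel. Then $-\Delta\dv X=6\dv X$, and so $\dv X=0$. It follows that
\[
0=\mathcal Q_{\bg_0}(X,X)=\frac12\int_{\Sp^4}|\mathcal L_X\bg_0|^2,
\]
that is, $X\in\mathfrak{so}(5)$.

The group $G\times O(2)$ contains the five coordinate reflections, and no nonzero skew-symmetric matrix commutes with all of them. Hence $\mathcal Q_{\bg_0}$ induces an isomorphism from the space of invariant $H^1$ fields onto its dual. The same holds for $\mathcal Q_\bg$ if $\zeta$ is small. As $W$ is invariant, \eqref{form} gives $W=0$.
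\end{proof}

\section{The behavior of the solution for small bodies}

Fix a ball $D=B(0,R)\subset\R^3$. Let $\mu,q$ be $G$-invariant functions of $y\in\R^3$, supported in $\overline D$, with $|\mu|,|q|\leq2$. For small $\e>0$ we regard them as functions on $\Sp^4$ by means of $x=\e y$. Then
\begin{equation}\label{zeta}
\zeta\leq C\e^{1/2},
\end{equation}
and Proposition \ref{reduced} applies. With $V$ the resulting potential, we define
\begin{equation}\label{Phi}
\Phi[\e,\mu,q](y)=1-\frac1{a\e^2}\log\frac{V(\e y)}{V(0)},\qquad y\in\overline D.
\end{equation}

\begin{proposition}\label{limit}
As $\e\to0$, uniformly with respect to $\mu$ and $q$ as above,
\[
\Phi[\e,\mu,q]-\Big(1+N[\mu+3q]-N[\mu+3q](0)+\frac\lambda6|y|^2\Big)\to0\quad\mbox{in }C^{1,\alpha}(\overline D).
\]
\end{proposition}

\begin{proof}
It suffices to consider an arbitrary sequence $(\e_j,\mu_j,q_j)$ with $\e_j\to0$, and to prove convergence along a subsequence. We omit the index $j$. Let $f=k(\partial_\tau,\partial_\tau)$, so that $V^2=1-|x|^2+f$, and set
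\[
v(y)=\frac{f(\e y)-f(0)}{2a\e^2},\qquad |y|<\frac1{2\e}.
\]
The function $f$ is even, because $-\mathrm{Id}\in G$. Together with \eqref{est} and \eqref{zeta}, this gives
\begin{equation}\label{v}
v(0)=0,\qquad\nabla v(0)=0,\qquad \|\nabla^2v\|_{L^6(|y|<1/(2\e))}\leq C\e^{-1/2}\|k\|_{W^{2,6}}\leq C.
\end{equation}

Write $Lk=S(\bg_0,\mu,q)+Q$, where $\|Q\|_{L^6}\leq C\e$. We take the $\tau\tau$-component of this equation in $\{|x|<1/2\}$. Since $\bg_0^{ij}=\delta_{ij}-x_ix_j$ and $S(\bg_0,\mu,q)_{\tau\tau}=-a(\mu+3q)(1-|x|^2)$, we obtain
\[
\big|\Delta_xf-2a(\mu+3q)\big|\leq C\big(|x|^2(1+|\nabla^2k|)+|\nabla k|+|k|+|Q|\big).
\]
Let us evaluate the right-hand side at $x=\e y$, with $y$ in a fixed ball, and estimate its norm in $L^6(dy)$. The first term is $O(\e^2)$. The terms $|\nabla k|$ and $|k|$ are $O(\e^{1/2})$ by the Sobolev embedding. The last one is at most $C\e^{-1/2}\|Q\|_{L^6}=O(\e^{1/2})$. Hence
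\[
\Delta v-(\mu+3q)\to0\qquad\mbox{in }L^6_{loc}(\R^3).
\]

Let $u=v+N[\mu+3q]-N[\mu+3q](0)$. It is even, and by the Calder\'on--Zygmund inequality it also satisfies $u(0)=0$, $\nabla u(0)=0$ and $\|\nabla^2u\|_{L^6(|y|<1/(2\e))}\leq C$. Along a subsequence, $u$ converges weakly in $W^{2,6}_{loc}$ and strongly in $C^{1,\alpha}_{loc}$. The limit is harmonic and its Hessian belongs to $L^6(\R^3)$. So the limit is affine, and then it is zero.

Finally, $V(\e y)^2=V(0)^2+\e^2(2av-|y|^2)$ and $V(0)\to1$. Since $v$ is bounded in $C^{1,\alpha}(\overline D)$,
\[
\Phi=1-\frac1{2a\e^2}\log\Big(1+\e^2\,\frac{2av-|y|^2}{V(0)^2}\Big)=1-v+\frac{|y|^2}{2a}+o(1)
\]
in $C^{1,\alpha}(\overline D)$. As $1/(2a)=\lambda/6$, the proof is complete.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\Omega_0=\Omega_{r_0}$ and $\varphi_0=\varphi_{\lambda,r_0}$, and fix $D=B(0,R)\supset\overline{\Omega_0}$. We define $\e$ by
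\[
h=a\e^2,
\]
so that $\e\to0$ as $\delta\to0$. All constants below depend only on the figure and on $G$.

\medskip
{\bf Step 1: the unknowns.} By nondegeneracy and the Inverse Function Theorem, $F(\lambda,\cdot)$ is injective on a closed ball $\mathcal N\subset C^{1,\alpha}_G(\Sp^2)$ centered at $r_0$. Moreover, for small $b\in C^{1,\alpha}_G(\Sp^2)$ there is $r(b)\in\mathcal N$ such that
\begin{equation}\label{rb}
F(\lambda,r(b))=-b,\qquad\|r(b)-r_0\|_{C^{1,\alpha}}\leq C\|b\|_{C^{1,\alpha}}.
\end{equation}
For small $\eta>0$, let
\[
\mathcal X=\big\{(b,e)\in C^{1,\alpha}_G(\Sp^2)\times C^{1,\alpha}_G(\overline D):\ \|b\|_{C^{1,\alpha}}\leq\eta,\ \|e\|_{C^{1,\alpha}}\leq\eta\big\},
\]
endowed with the topology of \emph{uniform} convergence. This is a compact convex set.

The map $b\mapsto r(b)$ is continuous for uniform convergence. Indeed, if $b_j\to b$, any subsequence of $r(b_j)$ has a further subsequence which converges uniformly to some $r\in\mathcal N$. Then $F(\lambda,r)=-b$, and so $r=r(b)$.

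Given $(b,e)\in\mathcal X$, we write
\[
r=r(b),\qquad\psi=\varphi_{\lambda,r}+e,\qquad d_r=\dist(\cdot,\partial\Omega_r).
\]
Since $(\lambda,r_0)$ is a figure, there are $c>0$ and a collar
\[
\mathcal C=\{t\omega:\ |t-r_0(\omega)|\leq t_0\}\subset D\setminus\{0\}
\]
such that $\partial_{\rm rad}\varphi_0\leq-2c$ in $\mathcal C$ and $\varphi_0\geq2cR$ in $\Omega_0\setminus\mathcal C$. We fix $\eta$ so small that, for all $(b,e)\in\mathcal X$,
\[
\partial\Omega_r\subset\mathcal C,\qquad\partial_{\rm rad}\psi\leq-c\ \mbox{ in }\mathcal C,\qquad\psi\geq cR\ \mbox{ in }\Omega_0\setminus\mathcal C.
\]
Integrating along rays, we see that
\begin{equation}\label{inactive}
\psi=0\ \mbox{ on }\partial\Omega_r\quad\Longrightarrow\quad\psi\geq c\,d_r\ \mbox{ in }\Omega_r .
\end{equation}

\medskip
{\bf Step 2: the fixed point.} Let $\tilde\psi=\max\{\psi,c\,d_r\}$ in $\Omega_r$. This function is positive, and bounded uniformly on $\mathcal X$. For small $\delta$ we have $\tilde\psi\leq1/\delta$, and we can define
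\[
\mu=\frac{\varrho(h\tilde\psi)}{\rho_*},\quad q=\frac{P(h\tilde\psi)}{\rho_*}\quad\mbox{in }\Omega_r,\qquad\mu=q=0\quad\mbox{outside }\Omega_r.
\]
By \eqref{homog} and the monotonicity of $\varrho$, we have $0\leq\mu\leq2$. Also $|\mu-1|<\delta$ at the points of $\Omega_r$ where $d_r\geq\delta/c$. The rest of $\Omega_r$ has measure at most $C\delta$. By \eqref{P}, $0\leq q\leq2(\exp(h\tilde\psi)-1)\leq C\delta$. Therefore
\begin{equation}\label{close}
\|\mu+3q-\chi_{\Omega_r}\|_{L^6(\R^3)}\leq C\delta^{1/6}.
\end{equation}

We define $\mathcal T(b,e)=(b',e')$ by
\[
e'=\Phi[\e,\mu,q]-\varphi_{\lambda,r},\qquad b'(\omega)=e'\big(r(\omega)\omega\big).
\]
Both functions are $G$-invariant, and $\|b'\|_{C^{1,\alpha}}\leq C\|e'\|_{C^{1,\alpha}}$. The operator $N$ is bounded from $L^6(D)$ to $C^{1,\alpha}(\overline D)$. Hence Proposition \ref{limit} and \eqref{close} imply that
\begin{equation}\label{small}
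\sup_{\mathcal X}\big(\|b'\|_{C^{1,\alpha}}+\|e'\|_{C^{1,\alpha}}\big)\to0\qquad\mbox{as }\delta\to0,
\end{equation}
uniformly over all admissible $\Lambda$, $h$ and equations of state. So $\mathcal T$ maps $\mathcal X$ into itself if $\delta$ is small.

The map $\mathcal T$ is continuous. Indeed, uniform convergence of $(b,e)$ implies that of $r$ and $\psi$. Then $\mu$ and $q$ converge almost everywhere, and hence in $L^6$. By Proposition \ref{reduced}, $\Phi$ converges uniformly.

By the Schauder fixed point theorem, $\mathcal T$ has a fixed point $(b,e)$.

\medskip
{\bf Step 3: the fixed point is a static star.} Since $e'=e$, we have $\psi=\Phi$. Since $b'=b$, \eqref{rb} gives
\[
\psi\big(r(\omega)\omega\big)=F(\lambda,r)(\omega)+b(\omega)=0 .
\]
By \eqref{inactive}, $\tilde\psi=\Phi>0$ in $\Omega_r$. Thus $p=\rho_*q=P(h\Phi)$ is positive in $\mathcal B=\e\Omega_r$ and vanishes on $\partial\mathcal B$, and $\rho_*\mu=\rho(p)$ in $\mathcal B$. In particular $q$ is Lipschitz on $\Sp^4$.

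By \eqref{Phi} and the choice of $\e$, the function $h\Phi+\log V$ is constant. Hence \eqref{P} yields \eqref{euler}. By Lemma \ref{gauge}, $\bg$ solves \eqref{E4}. Multiplying $g$ by $3/\Lambda$ we obtain a solution of \eqref{static}, whose regularity is given by Proposition \ref{reduced}. It is a $G$-invariant static star, and its central pressure is $P(h\Phi(0))=P(h)$.

\medskip
{\bf Step 4: the degree of symmetry.} Suppose that for a sequence $\delta_j\to0$ we obtain stars with degree of symmetry at least $n=d(r_0)+1$. By \eqref{small} and \eqref{rb}, we have $r_j\to r_0$ in $C^{1,\alpha}$ and $\Phi_j\to\varphi_0$ in $C^1(\overline D)$.

Fix a closed ball $Z\subset D\setminus\overline{\Omega_0}$. For large $j$, a fixed neighborhood of $Z$ corresponds to a part of the vacuum region. There, the components of $\bg_j$ in the coordinates $(x,\tau)$, regarded as functions of $y=x/\e_j$, tend to those of the Euclidean metric in $C^{1,\alpha}$. They solve the elliptic system \eqref{red} with $S=0$. After multiplication by $\e_j^2$, the coefficients of that system are smooth functions of $\e_j$, $y$, the unknowns and their first $y$-derivatives. By Schauder estimates the convergence on $Z$ is smooth. In other words, $\e_j^{-2}g_j\to|dy|^2$ in $C^\infty(Z)$.

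The vacuum region is connected, so its Killing fields are determined by their $1$-jets at the center of $Z$. We choose Killing fields $X_j^1,\dots,X_j^n$ which annihilate $V_j$ and whose $1$-jets, in the coordinates $y$, are orthonormal. The second covariant derivative of a Killing field is a contraction of the field with the curvature tensor. Hence these fields are bounded in $C^2(Z)$. A subsequence converges in $C^1(Z)$ to linearly independent Euclidean Killing fields $X^1,\dots,X^n$.

Since $X_j^i(\Phi_j)=0$, we get $X^i(\varphi_0)=0$ in $Z$. The function $\varphi_0$ is real analytic in the connected set $\R^3\setminus\overline{\Omega_0}$, and of class $C^1$ in $\R^3$. So $X^i(\varphi_0)=0$ also on $\partial\Omega_0$, where $\nabla\varphi_0$ is a nonzero normal vector. Then all the fields $X^i$ are tangent to $\partial\Omega_0$, which contradicts $n>d(r_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liquid}]
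Take $\sigma$, $\mathcal E$ and the figures of Proposition \ref{figures}. Here $\rho_*=\rho_0=\varrho(0)$. Since $\varrho$ is continuous, the assumptions of Theorem \ref{main} hold for all small $h>0$. This proves b). In case a) the star is invariant under $O(2)\subset G$, so its degree of symmetry is exactly $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gas}]
Fix one figure given by Proposition \ref{figures}, b), and the corresponding $\delta$. Choose $\gamma_0$ so that
\[
|s^{1/(\gamma-1)}-1|<\delta/2\qquad\mbox{for all }s\in[\delta,1/\delta],\ \gamma\geq\gamma_0.
\]
For $p=\kappa\rho^\gamma$ we have $H=\frac{\gamma}{\gamma-1}\log(1+\kappa\rho^{\gamma-1})$ and $H_\infty=\infty$. Let $h$ be the enthalpy at the density $\rho_*=\Lambda/(4\pi\lambda)$. As $\Lambda\to0$ we have $h\to0$, and
\[
\frac{\varrho(sh)}{\rho_*}=\left(\frac{\exp\big(\frac{\gamma-1}\gamma sh\big)-1}{\exp\big(\frac{\gamma-1}\gamma h\big)-1}\right)^{1/(\gamma-1)}\longrightarrow s^{1/(\gamma-1)}
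\]
uniformly in $[\delta,1/\delta]$. So Theorem \ref{main} applies for all small $\Lambda>0$.
\end{proof}

\section{Appendix}

Here we verify condition $(G_\ell)$ for the two groups used above. Both contain the coordinate reflections. We denote by $\langle\cdot\rangle$ the mean value on $\Sp^2$, and recall that
\[
\big\langle\omega_1^{2i}\omega_2^{2j}\omega_3^{2k}\big\rangle=\frac{(2i-1)!!\,(2j-1)!!\,(2k-1)!!}{(2i+2j+2k+1)!!}.
\]

\subsection{The case $\ell=2$}
Let $G=O(2)\times\mathbb Z_2$ act on $\R^2\times\R$. The invariant harmonics of degree $2$ are the multiples of $Y=\omega_3^2-\frac13$, and
\[
\langle Y^3\rangle=\frac17-\frac15+\frac2{27}=\frac{16}{945}\neq0 .
\]

\subsection{The case $\ell=4$}
Let $G$ be the group of signed permutations of the coordinates, that is, the full symmetry group of the cube. The invariant homogeneous quartics are spanned by $|y|^4$ and $\sum y_i^4$. Hence the invariant harmonics of degree $4$ are the multiples of $Y=\Sigma-\frac35$, where $\Sigma=\sum\omega_i^4$. We have
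\[
\langle\Sigma\rangle=\frac35,\qquad\langle\Sigma^2\rangle=\frac{3\cdot105+6\cdot9}{945}=\frac{41}{105},
\]
\[
\langle\Sigma^3\rangle=\frac{3\cdot10395+18\cdot315+6\cdot27}{135135}=\frac{1371}{5005}.
\]
Therefore
\[
\langle Y^3\rangle=\frac{1371}{5005}-\frac{123}{175}+\frac{54}{125}=\frac{384}{125125}\neq0 .
\]

\end{document}
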